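\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}[thm]{Question}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Poisson pair correlation for Apollonian curvatures]{Poisson Pair Correlation for the Curvatures of Apollonian Gaskets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Up to similarity, bounded Apollonian gaskets form a two-parameter family. We prove that, outside a set of parameters of Hausdorff dimension less than $2$, the curvatures of a gasket have the pair correlation of a Poisson process at the scale of their mean gap, with a power-saving error. For these gaskets we deduce the Poisson number variance, together with real analogues of the multiplicity and prime-counting conjectures for integral gaskets. The input from harmonic analysis is local smoothing for the wave equation in the plane.
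\end{abstract}

\maketitle

\section{Introduction}

\subsection{The problem and the main results}
Four mutually tangent circles generate an Apollonian gasket: one inscribes a new circle in every curvilinear triangle, and continues forever. The gasket is \emph{bounded} if one of its circles encloses the others. We list the curvatures of the enclosed circles, with multiplicity, as $b_1\le b_2\le\cdots$. Their growth was determined by Kontorovich and Oh \cite{KO}, and the error term is known to be a power smaller than the main term.

\begin{thm}[Lee--Oh \cite{LO}, Vinogradov \cite{Vi}]\label{count}
There is $\eta>0$ such that every bounded Apollonian gasket satisfies
\[
\#\{i:b_i\le T\}=c\,T^\delta+O(T^{\delta-2\eta}).
\]
Here $\delta=1.30568\ldots$ is the Hausdorff dimension of the gasket, while $c>0$ and the implied constant depend on the gasket.
\end{thm}

We fix such an $\eta$ with $\eta\le(\delta-1)/4$. Since $\delta>1$, the mean gap between curvatures near $T$ has order $T^{1-\delta}$ and tends to zero. Theorem \ref{count} only resolves windows longer than $T^{1-2\eta}$.

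Zhang \cite{Zh} began the fine-scale study of gaskets with the \emph{centers} of the circles. He proved that their pair correlation has a limit, which vanishes near the origin. We ask the corresponding question about the \emph{sizes} of the circles.

\begin{que}\label{que}
Given $s>0$, how many other curvatures lie within $s$ mean gaps of a typical curvature?
\end{que}

The numbers $\lambda_i=c\,b_i^\delta$ have mean gap $1$. Their pair correlation function is
\[
R_N(s)=\frac1N\#\{(i,j):\ i\ne j,\ \lambda_i,\lambda_j\le N,\ |\lambda_i-\lambda_j|\le s\}.
\]
For a Poisson process of intensity one, $R_N(s)\to2s$. This cannot hold for every gasket. If all the $b_i$ are integers, the pigeonhole principle gives $R_N(0)\to\infty$. If the gasket has a mirror symmetry, almost all curvatures come in equal pairs. We show that the failures are rare.

Fix a gasket $\cP$ bounded by the unit circle. For $p\in\CC$ with $|p|>1$, let $\cP_p$ be the image of $\cP$ under inversion in the circle of radius one centered at $p$. Every bounded gasket is similar to some $\cP_p$ (see Section \ref{s:back}), and the sequence $(\lambda_i)$ is a similarity invariant.

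\begin{thm}[Poisson pair correlation]\label{main}
There are $\kappa>0$ and a set $E\subset\{|p|>1\}$ of Hausdorff dimension at most $2-\kappa$ with the following property. For $p\notin E$, the gasket $\cP_p$ satisfies
\[
R_N(s)=2s\bigl(1+O_p(N^{-\kappa})\bigr)\qquad\text{uniformly for } N^{-\kappa}\le s\le N^{\kappa}.
\]
In particular, the curvatures of almost every Apollonian gasket have Poisson pair correlation.
\end{thm}

Thus the centers repel one another, but the curvatures show neither repulsion nor clustering. The set $E$ has dimension at least $1$, because mirror-symmetric gaskets occur along arcs of circles in the $p$-plane.

Write $n(x,L)=\#\{i:x<\lambda_i\le x+L\}$.

\begin{cor}[Poisson number variance]\label{var}
For $p\notin E$ and $1\le L\le N^\kappa$,
\[
\frac1N\int_0^N\bigl(n(x,L)-L\bigr)^2dx=L+O_p(L^2N^{-\kappa}).
\]
\end{cor}

So almost all windows contain asymptotically the expected number of curvatures as soon as that number tends to infinity, however slowly. The next statement should be compared with the conjectures on integral gaskets recalled in Section \ref{s:hist}.

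\begin{cor}[Integer parts]\label{int}
There is $\kappa'>0$ such that, for $p\notin E$, the multiplicities $r(m)=\#\{i:\lfloor b_i\rfloor=m\}$ satisfy
\[
\sum_{1\le m\le T}\bigl|r(m)-c\,\delta m^{\delta-1}\bigr|\ll_p T^{\delta-\kappa'}.
\]
Consequently $r(m)>0$ for all but $O_p(T^{1-\kappa'})$ integers $1\le m\le T$, and
\[
\#\{i: b_i\le T,\ \lfloor b_i\rfloor\text{ is prime}\}\sim c\,T^\delta/\log T.
\]
\end{cor}

All three results come from one comparison between scales. For an enclosed circle $C$ of $\cP$, let $b_C$ be its curvature and $b_C(p)$ the curvature of its image in $\cP_p$. Fix $A\ge2$ and put $\cP(T)=\{C:T/A\le b_C\le AT\}$. For $\cS\subset\cP(T)$, define
\[
D_\cS(p,\Delta)=\frac1{2\Delta}\#\{(C,C')\in\cS^2:\ C\ne C',\ |b_C(p)-b_{C'}(p)|\le\Delta\}.
\]
For $\cS=\cP(T)$ this is expected to have order $T^{2\delta-1}$. Put $\Delta_*=T^{1-\eta}$. Windows of this length are within reach of Theorem \ref{count}.

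\begin{thm}[Comparison of scales]\label{scales}
There are $\omega,\sigma>0$ with the following property. For every compact set $\cK\subset\{|p|>1\}$, every $\cS\subset\cP(T)$, and all $\Delta$ with $T^{1-\delta-\omega}\le\Delta\le\Delta_*$,
\[
\int_\cK\bigl|D_\cS(p,\Delta)-D_\cS(p,\Delta_*)\bigr|\,dp\ll_{\cK,A}T^{2\delta-1-\sigma}.
\]
\end{thm}

\begin{remark}
The proofs use only three facts: the enclosed disks are disjoint, the Assouad dimension of the gasket is $\delta\in(1,2)$, and Theorem \ref{count} holds for $\cP$ and each $\cP_p$. They therefore apply to any bounded circle packing with these properties. For other Kleinian packings, the Assouad dimension is computed in \cite{Fr} and effective counts are given in \cite{KL,Ed}.
\end{remark}

\begin{remark}
We do not exhibit a specific gasket outside $E$, and we prove nothing new about integral gaskets. Higher correlations and the law of consecutive gaps remain open.
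\end{remark}

\subsection{Outline of the method}
For two circles $C,C'$, the equation $b_C(p)=b_{C'}(p)$ defines a circle in the $p$-plane, and the inequality $|b_C(p)-b_{C'}(p)|\le\Delta$ defines an annulus around it. At the scale of the mean gap we have to show that about $T^{2\delta}$ annuli of width $T^{-\delta}$ cover a region evenly. A variance computation would require a strong bound on the number of tangencies between these annuli. We avoid it by working in $L^1$ and using the following theorem.

\begin{thm}[Guth--Wang--Zhang \cite{GWZ}]\label{gwz}
Let $K\ge1$, and let $f\in L^4(\RR^2)$ have Fourier support in $\{K/2\le|\xi|\le2K\}$. Then, for every $\nu>0$,
\[
\|e^{\pm it|D|}f\|_{L^4(\RR^2\times[1,2])}\ll_\nu K^\nu\|f\|_4,
\]
where $e^{\pm it|D|}$ is the Fourier multiplier $e^{\pm it|\xi|}$.
\end{thm}

By duality, a family of circles has small oscillation at frequency $K$ if its parameters have dimension greater than $1$ at scale $1/K$. This use of local smoothing is due to Wolff \cite{Wo}, who applied it to the measure of unions of circles.

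The distribution of the centers gives dimension greater than $1$ at coarse scales. At the mean gap it gives dimension exactly $1$, so the problem is critical. The main new step is Proposition \ref{energy}, which gains a small power there. If it failed, many different inversions would each match a large part of the gasket with the gasket itself. Following nearby circles through these inversions forces an identity between angles. Two applications of Cauchy--Schwarz then show that many quadruples of centers are nearly concyclic, which is impossible when $\delta>1$.

\subsection{Earlier work}\label{s:hist}
Berry and Tabor \cite{BT} predicted Poisson statistics for the spectra of generic integrable systems. Sarnak \cite{Sa} proved Poisson pair correlation for almost every flat two-dimensional torus, and Theorem \ref{main} is modeled on his result. Eskin, Margulis and Mozes \cite{EMM} and Marklof \cite{Ma} obtained such results for quadratic forms under explicit Diophantine conditions. For dilated sequences modulo one, see Rudnick and Sarnak \cite{RS}. The idea of reducing a metric pair correlation problem to a power saving in an energy is taken from Aistleitner, Larcher and Lewko \cite{ALL}.

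For gaskets, the known fine-scale laws concern positions: tangency points in \cite{RZ} and centers in \cite{Zh}. They come from the equidistribution of expanding horospheres and are not Poissonian. To our knowledge, no statistic of the curvatures of a gasket has previously been determined at the scale of their mean gap.

For integral gaskets, the local--global conjecture of \cite{GLMWY,FS} asserted that every large admissible integer is a curvature. Bourgain and Kontorovich \cite{BK} proved this for a set of density one. Haag, Kertzer, Rickards and Stange \cite{HKRS} disproved the original statement and proposed a corrected one. Fuchs and Sanden \cite{FS} also gave conjectural asymptotics for the average multiplicity of a curvature and for the number of circles of prime curvature. Corollary \ref{int} is a counterpart of these predictions for generic real gaskets.

\subsection{Plan of the paper}
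Section \ref{s:back} collects the facts we need about inversions and centers. Section \ref{s:setup} rewrites $D_\cS$ in terms of circular means. Section \ref{s:energy} proves the energy estimate, and Section \ref{s:smooth} completes the proof of Theorem \ref{scales}. In Section \ref{s:final} we deduce Theorem \ref{main} and its corollaries.

\subsection{Notation}
We write $X\ll Y$ or $X=O(Y)$ for $|X|\le\mathrm{const}\cdot Y$, and $X\asymp Y$ for $X\ll Y\ll X$. We write $X\lessapprox Y$ if $X\ll_\nu T^\nu Y$ for every $\nu>0$. Constants may depend on $\cP$, $\cK$ and $A$, and $T$ is assumed large. The following exponents are fixed throughout:
\begin{gather*}
a=\frac{\delta-1}2,\qquad \gamma=\frac{(\delta-1)^2}{250},\qquad \omega=\min\Bigl\{\frac\gamma2,\,2-\delta\Bigr\},\\
\beta=\min\Bigl\{a\eta,\,\frac\gamma2\Bigr\},\qquad \eps=\frac\beta{100},\qquad \sigma=a\eps.
\end{gather*}

\section{Inversions and centers}\label{s:back}

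Any two Apollonian gaskets are M\"obius equivalent, and the symmetry group of a gasket is transitive on its circles. Hence a given bounded gasket is the image of $\cP$ under a M\"obius map that sends the outer circle to the outer circle. The pole $p$ of this map lies outside the closed unit disk. After composing with a symmetry of $\cP$, we may assume $p\ne\infty$. The map is then the inversion at $p$ followed by a similarity, so the gasket is similar to $\cP_p$.

If $C$ has center $z_C$, its image in $\cP_p$ has curvature
\begin{equation}\label{curv}
b_C(p)=b_C|p-z_C|^2-b_C^{-1}.
\end{equation}
The ratio $b_C(p)/b_C=|p-z_C|^2-b_C^{-2}$ is at least $(|p|-1)^2$. Therefore, uniformly in $C$ and in $p,p'\in\cK$,
\begin{equation}\label{lip}
b_C(p)\asymp b_C,\qquad |b_C(p)-b_C(p')|\ll b_C|p-p'|.
\end{equation}

Let $\Lambda$ be the closure of the union of the circles of $\cP$. Fraser \cite{Fr} proved that the limit set of a non-elementary geometrically finite Kleinian group has Assouad dimension $\max\{\delta,k_{\max}\}$, where $k_{\max}$ is the largest rank of a cusp. For the gasket $k_{\max}=1$. Thus, for every $\nu>0$ and $0<r'<r$, the part of $\Lambda$ in a disk of radius $r$ can be covered by $O_\nu((r/r')^{\delta+\nu})$ disks of radius $r'$.

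\begin{lem}\label{centers}
Let $1/T\le r\ll1$. The centers of the circles in $\cP(T)$ have the following properties.
\begin{enumerate}[\rm(i)]
\item Their mutual distances are $\gg1/T$.
\item A disk of radius $r$ contains $\lessapprox(rT)^\delta$ of them.
\item They can be covered by $\lessapprox r^{-\delta}$ disks of radius $r$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i), which is also a basic observation in \cite{Zh}, holds because the enclosed disks are disjoint. Each center lies within $A/T$ of $\Lambda$. So (ii) follows from (i) and the covering bound with $r'=1/T$, and (iii) follows from the covering bound applied to all of $\Lambda$.
\end{proof}

\section{From pairs of circles to annuli}\label{s:setup}

Fix $\cS\subset\cP(T)$ and $T^{1-\delta-\omega}\le\Delta\le\Delta_*$. For distinct $C,C'\in\cS$, write $z,z'$ for their centers and $b,b'$ for their curvatures. Put
\[
B=b-b',\qquad q(p)=b_C(p)-b_{C'}(p).
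\]
Call the ordered pair $(C,C')$ \emph{good} if
\[
|z-z'|\ge T^{-\eps}\qquad\text{and}\qquad |B|\ge T^{1-2\eps}.
\]
Let $D^{\rm good}_\cS(p,\Delta)$ be the contribution of the good pairs to $D_\cS(p,\Delta)$.

\subsection{Discarding the other pairs}

\begin{lem}\label{bad}
We have
\[
\int_\cK\bigl(D_\cS(p,\Delta)-D^{\rm good}_\cS(p,\Delta)\bigr)\,dp\lessapprox T^{2\delta-1-2\sigma}.
\]
\end{lem}

\begin{proof}
We first claim that
\begin{equation}\label{area}
\operatorname{area}\{p\in\cK:|q(p)|\le\Delta\}\ll\frac{\Delta}{T|z-z'|}.
\end{equation}
By \eqref{curv}, $\nabla q(p)=2B(p-z)+2b'(z'-z)$. Suppose that $|B|$ is at most a sufficiently small constant times $T|z-z'|$. Then, on a fixed disk containing $\cK$, the derivative of $q$ in the direction $z'-z$ is $\gg T|z-z'|$, and \eqref{area} follows. Otherwise $q(p)=B|p-w|^2+\mathrm{const}$ for some $w$. The whole set $\{|q|\le\Delta\}$ then has area at most $2\pi\Delta/|B|$, which again gives \eqref{area}.

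By Lemma \ref{centers}, there are $\lessapprox T^{2\delta}r^\delta$ pairs with $|z-z'|\asymp r$. Sum \eqref{area} over dyadic $r$ with $1/T\ll r\ll T^{-\eps}$ and divide by $2\Delta$. The pairs with $|z-z'|<T^{-\eps}$ contribute $\lessapprox T^{2\delta-1-\eps(\delta-1)}=T^{2\delta-1-2\sigma}$.

By Theorem \ref{count} for $\cP$, there are $O(T^{2\delta-2\eps})$ pairs with $|B|<T^{1-2\eps}$. Those with $|z-z'|\ge T^{-\eps}$ contribute $O(T^{2\delta-1-\eps})$, which is smaller.
\end{proof}

\subsection{The circle attached to a good pair}
For a good pair, set
\[
w=\frac{bz-b'z'}{B},\qquad \rho=\frac{\sqrt{bb'}\,|z-z'|}{|B|}.
\]
Then
\begin{equation}\label{sizes}
T^{-\eps}\ll\rho\ll T^{2\eps},\qquad T^{1-\eps}\ll|B|\rho\ll T.
\end{equation}
We have $z-w=b'(z'-z)/B$ and $z'-w=b(z'-z)/B$. Hence $z-w$ is a real multiple of $z'-z$, and
\begin{equation}\label{inv}
|z-w|\asymp\rho,\qquad z'=\iota_{w,\rho}(z),\qquad\text{where }\ \iota_{w,\rho}(u)=w+\frac{\rho^2}{\overline{u-w}}.
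\end{equation}
In words, inversion in the circle with center $w$ and radius $\rho$ exchanges the two centers.

Expanding \eqref{curv} gives
\[
q(p)=B\Bigl(|p-w|^2-\rho^2+\frac1{bb'}\Bigr).
\]
So $\{|q|\le\Delta\}$ is the union of the circles with center $w$ and radii
\[
t(s)=\Bigl(\rho^2-\frac1{bb'}+\frac s{|B|}\Bigr)^{1/2},\qquad |s|\le\Delta.
\]
Here $1/(bb')\ll\Delta/|B|\ll T^{2\eps-\eta}=o(\rho^2)$, because $\delta+\omega\le2$ and $4\eps<\eta$. By \eqref{sizes},
\begin{equation}\label{spread}
|t(s)-\rho|\le\ell\quad\text{for some fixed }\ell\asymp\Delta T^{\eps-1},\qquad \frac{ds}{dt}=2|B|t\ll T.
\end{equation}

Let $\cA f(w,t)$ be the mean of $f$ over the circle with center $w$ and radius $t$. Define a measure on $\RR^2\times(0,\infty)$ by
\[
\fm_\Delta=\sum_{\text{good pairs}}\frac{\pi}{|B|}\cdot\frac1{2\Delta}\int_{-\Delta}^{\Delta}\mathrm{Dirac}_{(w,t(s))}\,ds.
\]
Polar coordinates give, for every bounded measurable $f$,
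\begin{equation}\label{dual}
\int_{\RR^2} f(p)\,D^{\rm good}_\cS(p,\Delta)\,dp=\int\cA f\,d\fm_\Delta.
\end{equation}
The total mass is independent of $\Delta$ and satisfies
\begin{equation}\label{mass}
|\fm_\Delta|\lessapprox T^{2\delta-1+2\eps}.
\end{equation}

\section{Pairs that share an inversion}\label{s:energy}

For $K\ge T^{2\eps}$, tile $\RR^3$ by cubes $Q$ of side $1/K$. Let $n_Q$ be the number of good pairs whose point $(w,\rho)$ lies in $Q$. The \emph{energy} at scale $1/K$ is
\[
\cE(K)=\sum_Qn_Q^2.
\]

\begin{prop}\label{energy}
For all $K\ge T^{2\eps}$,
\begin{equation}\label{e1}
\cE(K)\lessapprox T^{3\delta}(1+T/K)^\delta.
\end{equation}
For $K\ge T^{1+a}$,
\begin{equation}\label{e2}
\cE(K)\ll T^{3\delta-\gamma}.
\end{equation}
\end{prop}

We prove \eqref{e2} by reducing it to the following bound on nearly concyclic quadruples.

\begin{lem}\label{concyclic}
Consider quadruples $(x,x',y,y')$ of centers of circles in $\cP(T)$ with $x,x'\notin\{y,y'\}$ and
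\begin{equation}\label{cross}
\arg\frac{(y-x)(y'-x')}{(y-x')(y'-x)}\in\pi\ZZ+O(T^{-a}).
\end{equation}
There are $\lessapprox T^{4\delta-a^2}$ of them.
\end{lem}

\begin{proof}
Put $h=T^{-a/2}$, so that $h^{\delta-1}=T^{-a^2}$. By Lemma \ref{centers}(ii), there are $\lessapprox T^{4\delta}h^\delta$ quadruples with $|x-x'|<h$.

Now fix $x,x',y$ with $|x-x'|\ge h$. Put $\phi=\arg\frac{y-x}{y-x'}$ and
\[
F(u)=\operatorname{Im}\bigl(e^{i\phi}(u-x')\overline{(u-x)}\bigr).
\]
Condition \eqref{cross} implies $|F(y')|\ll h^2$. The function $F$ is a real multiple of $|u|^2$ plus an affine function. It vanishes at $x$, where its gradient has length $|x-x'|$. Its zero set $\Sigma$ is therefore a circle or a line, and
\[
|F(u)|\ge\tfrac12|x-x'|\operatorname{dist}(u,\Sigma).
\]
Thus $y'$ lies within $O(h)$ of $\Sigma$. The part of this neighborhood inside the unit disk is covered by $O(1/h)$ disks of radius $h$. By Lemma \ref{centers}(ii), there are $\lessapprox T^\delta h^{\delta-1}$ choices of $y'$.
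\end{proof}

\begin{proof}[Proof of Proposition \ref{energy}]
Suppose that the good pairs $(C_1,C_2)$ and $(C_3,C_4)$ belong to the same cube. Let $z_1,\dots,z_4$ be their centers, and let $\iota=\iota_{w,\rho}$ be the inversion of the first pair. In the region $|u-w|\asymp\rho$, the derivatives of $\iota_{w,\rho}(u)$ with respect to $w$ and $\rho$ are bounded. Also $1/K=o(\rho)$. So \eqref{inv} gives
\begin{equation}\label{match}
z_2=\iota(z_1),\qquad z_4=\iota(z_3)+O(1/K).
\end{equation}
Once $C_1,C_2,C_3$ are chosen, Lemma \ref{centers}(ii) leaves $\lessapprox(1+T/K)^\delta$ choices of $C_4$. This proves \eqref{e1}.

Since $\cE(K')\ll\cE(K)$ for $K'\ge K$, it suffices to prove \eqref{e2} for $K=T^{1+a}$. Suppose, for a contradiction, that $\cE(K)\ge T^{3\delta-\gamma}$ and $T$ is large.

\smallskip
\emph{Step 1: many pairs have a close companion.} By \eqref{match} and Lemma \ref{centers}(i), two different pairs in the same cube have different first circles. In particular $n_Q\lessapprox T^\delta$. Call $Q$ \emph{rich} if $n_Q\ge T^{\delta-2\gamma}$. The cubes that are not rich contribute $\lessapprox T^{3\delta-2\gamma}$ to $\cE(K)$. So the rich cubes contribute at least half of $\cE(K)$, and together they contain $\gtrapprox T^{2\delta-\gamma}$ pairs.

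Put $r=T^{3\gamma-1}$. By Lemma \ref{centers}(iii), the centers can be divided into at most $\frac12T^{\delta-2\gamma}$ classes, each of diameter at most $2r$. In a rich cube, at least half of the pairs therefore have their first center in the same class as the first center of another pair of that cube. We obtain $\gtrapprox T^{2\delta-\gamma}$ good pairs $(C_1,C_2)$, each having a companion $(C_3,C_4)$ in its own cube with
\[
1/T\ll|z_3-z_1|\le2r.
\]

\smallskip
\emph{Step 2: an identity between angles.} For such a pair and its companion, \eqref{match} gives
\[
z_4-z_2=-\frac{\rho^2\,\overline{(z_3-z_1)}}{\overline{(z_1-w)}\ \overline{(z_3-w)}}+O(T^{-1-a}).
\]
The main term has modulus $\asymp|z_3-z_1|$. Hence $0<|z_4-z_2|\ll r$, and the error term changes the argument by $O(T^{-a})$. Moreover $\arg(z_3-w)=\arg(z_1-w)+O(r/\rho)$, with $r/\rho\ll T^{-a}$. Finally, $z_1-w$ is a real multiple of $z_2-z_1$. Taking arguments, we find
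\begin{equation}\label{angle}
\arg(z_3-z_1)+\arg(z_4-z_2)\equiv\pi+2\arg(z_2-z_1)+O(T^{-a})\pmod{2\pi}.
\end{equation}

\smallskip
\emph{Step 3: counting four-cycles.} Call an ordered pair of distinct centers at distance $O(r)$ an \emph{arrow}, and call its first point its \emph{tail}. Each center is the tail of $\lessapprox(rT)^\delta\le T^{6\gamma}$ arrows. So the number of arrows is $V\lessapprox T^{\delta+6\gamma}$.

Form a bipartite graph with a copy of the set of arrows on each side. For each pair and companion found in Step 1, join $(z_1,z_3)$ on the left to $(z_2,z_4)$ on the right. The graph has $M\gtrapprox T^{2\delta-\gamma}$ edges. Consider quadruples consisting of two left arrows and two right arrows, repetitions allowed, with all four edges present. Two applications of Cauchy--Schwarz show that their number is at least
\[
M^4/V^4\gtrapprox T^{4\delta-28\gamma}.
\]

Take such a quadruple, with left tails $x,x'$ and right tails $y,y'$. In the alternating sum of \eqref{angle} over its four edges, the directions of the arrows cancel. What remains is \eqref{cross}. By Lemma \ref{concyclic}, the number of quadruples is therefore $\lessapprox T^{4\delta-a^2+24\gamma}$. The two bounds are incompatible for large $T$, because
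\[
52\gamma=\tfrac{52}{250}(\delta-1)^2<\tfrac14(\delta-1)^2=a^2.\qedhere
\]
\end{proof}

We now transfer the estimate to the measure $\fm_\Delta$.

\begin{cor}\label{flat}
For $K\ge T^{\eta/2}$, with $Q$ running over the cubes of side $1/K$,
\[
K\sum_Q\fm_\Delta(Q)^2\lessapprox T^{4\delta-2+6\eps-\beta}.
\]
\end{cor}

\begin{proof}
Let $\mathfrak n$ be the sum of the unit masses at the points $(w,\rho)$ of the good pairs. Let $\mathfrak u$ be the uniform probability measure on the segment $\{0\}\times[-\ell,\ell]$. By \eqref{spread} and the bound $1/|B|\le T^{2\eps-1}$,
\[
\fm_\Delta\ll T^{3\eps-1}\,\mathfrak n*\mathfrak u
\]
as an inequality between measures. Put $K'=\min\{K,1/\ell\}$. We claim that
\[
\sum_Q(\mathfrak n*\mathfrak u)(Q)^2\ll\frac{K'}K\,\cE(K').
\]
If $K'=K$, this follows from convexity, since $\mathfrak n*\mathfrak u$ is an average of translates of $\mathfrak n$. If $K'<K$, a cube of side $1/K$ receives only points of $\mathfrak n$ within $O(1/K')$ of it, and receives a fraction $O(K'/K)$ of the mass of each. Summing over the cubes of side $1/K'$ gives the claim.

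It remains to show that $K'\cE(K')\lessapprox T^{4\delta-\beta}$. We have $T^{\eta/2}\le K'\ll T^{\delta+\omega}$. If $K'\le T^{1+a}$, then \eqref{e1} gives
\[
K'\cE(K')\lessapprox T^{4\delta}\bigl(K'T^{-\delta}+K'^{\,1-\delta}\bigr)\le T^{4\delta}(T^{-a}+T^{-a\eta}).
\]
If $K'>T^{1+a}$, then \eqref{e2} gives $K'\cE(K')\ll T^{4\delta+\omega-\gamma}\le T^{4\delta-\gamma/2}$.
\end{proof}

\section{Local smoothing and the comparison of scales}\label{s:smooth}

\subsection{Circular means against a measure}

\begin{lem}\label{smooth}
Let $T^{\eta/2}\le K\ll T^{10}$, and let $f$ have Fourier support in $\{K/2\le|\xi|\le2K\}$. Then
\[
\Bigl|\int\cA f\,d\fm_\Delta\Bigr|\lessapprox T^{2\delta-1-\beta/5}\|f\|_4.
\]
\end{lem}

\begin{proof}
The operators $f\mapsto\cA f(\cdot,t)$ and $f\mapsto\partial_t\cA f(\cdot,t)$ are the Fourier multipliers $J_0(t|\xi|)$ and $-|\xi|J_1(t|\xi|)$. The Bessel functions $J_0(x)$ and $J_1(x)$ have asymptotic expansions in the terms $e^{\pm ix}x^{-1/2-j}$, $j\ge0$, and these expansions may be differentiated. We apply Theorem \ref{gwz} to finitely many terms; the remainder is a multiplier with kernel of negligible $L^1$ norm. Derivatives in $w$ fall on $f$ and cost a factor $O(K)$. Writing $G=\cA f$, we obtain
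\[
\|G\|_{L^4(\RR^2\times[1,2])}+K^{-1}\|\nabla G\|_{L^4(\RR^2\times[1,2])}\ll_\nu K^{-1/2+\nu}\|f\|_4.
\]
By scaling, the same bound holds on $\RR^2\times[t_0,2t_0]$ with an extra factor $t_0^{-1/4+\nu}$, provided $t_0K\ge1$. By \eqref{sizes}, the cubes $Q$ that meet the support of $\fm_\Delta$ lie in the region $T^{-\eps}\ll t\ll T^{2\eps}$.

On each cube, the Sobolev inequality in three dimensions gives
\[
\sup_Q|G|^4\ll K^3\int_Q\bigl(|G|^4+K^{-4}|\nabla G|^4\bigr).
\]
Summing over the cubes that meet the support, we get $\sum_Q\sup_Q|G|^4\lessapprox T^\eps K\|f\|_4^4$. H\"older's inequality, used twice, now yields
\begin{align*}
\int|G|\,d\fm_\Delta
&\le\Bigl(\sum_Q\fm_\Delta(Q)^{4/3}\Bigr)^{3/4}\Bigl(\sum_Q\sup_Q|G|^4\Bigr)^{1/4}\\
&\lessapprox T^{\eps/4}\,|\fm_\Delta|^{1/2}\Bigl(K\sum_Q\fm_\Delta(Q)^2\Bigr)^{1/4}\|f\|_4.
\end{align*}
By \eqref{mass} and Corollary \ref{flat}, this is $\lessapprox T^{2\delta-1-\beta/4+3\eps}\|f\|_4$. Since $\eps=\beta/100$, the lemma follows.
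\end{proof}

\subsection{Proof of Theorem \ref{scales}}
By Lemma \ref{bad}, we may replace $D_\cS$ by $D^{\rm good}_\cS$. By \eqref{dual}, it then suffices to show that
\begin{equation}\label{goal}
\Bigl|\int\cA f\,d\fm_\Delta-\int\cA f\,d\fm_{\Delta_*}\Bigr|\ll T^{2\delta-1-\sigma}
\end{equation}
for every measurable $f$ supported in $\cK$ with $|f|\le1$.

Choose a radial Schwartz function $\varphi$ whose Fourier transform equals $1$ for $|\xi|\le1$ and vanishes for $|\xi|\ge2$. Let $P_K$ be convolution with $K^2\varphi(K\,\cdot)$. Let $K_0$ and $K_1$ be the smallest powers of two exceeding $T^{\eta/2}$ and $T^{10}$. Decompose
\[
f=P_{K_0}f+\sum_{K_0<K\le K_1}(P_K-P_{K/2})f+(f-P_{K_1}f),
\]
where $K$ runs over powers of two.

The function $\cA P_{K_0}f$ is $O(K_0)$-Lipschitz. Each good pair contributes the same mass to $\fm_\Delta$ and to $\fm_{\Delta_*}$. By \eqref{spread}, both contributions lie within $O(T^{\eps-\eta})$ of the point $(w,\rho)$. So the first term contributes to the left side of \eqref{goal} at most
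\[
O(|\fm_\Delta|K_0T^{\eps-\eta})\lessapprox T^{2\delta-1-\eta/2+3\eps}.
\]

The middle sum has $O(\log T)$ terms, each with $L^4$ norm $O(1)$. We apply Lemma \ref{smooth} to $\fm_\Delta$ and $\fm_{\Delta_*}$ separately. The contribution is $\lessapprox T^{2\delta-1-\beta/5}$.

For the last term, return to the left side of \eqref{dual}. If $\chi$ is the indicator function of one of the annuli, its perimeter is $O(T^{2\eps})$, so $\|\chi-P_{K_1}\chi\|_1\ll T^{2\eps-10}$. There are $O(T^4)$ annuli, and $\Delta\ge1/T$. So the last term contributes $O(1)$.

All three bounds are $O(T^{2\delta-1-\sigma})$. This proves \eqref{goal}, and with it Theorem \ref{scales}.\qed

\section{Pair correlation and number variance}\label{s:final}

\subsection{Pair correlation}
We prove Theorem \ref{main}. The exponents in Theorem \ref{scales} do not depend on $\cK$. It is therefore enough to treat the points $p$ in the interior of a fixed compact annulus $\cK\subset\{|p|>1\}$, and then take a countable union of exceptional sets. Let $T$ run over powers of two, and put $\theta=T^{-\sigma/20}$.

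\smallskip
\emph{Step 1: the exceptional set.} Consider all triples $(p_0,I,\Delta)$ of the following form:
\begin{itemize}
\item $p_0\in\cK\cap\theta\ZZ^2$;
\item $I\subset[T/4,8T]$ is an interval with endpoints in $\theta T\ZZ$;
\item $\Delta=\Delta_*(1+\theta)^{-m}\ge T^{1-\delta-\omega}$ for an integer $m\ge0$.
\end{itemize}
There are $O(\theta^{-5}\log T)$ such triples. By \eqref{lip}, the sets $\cS(p_0,I)=\{C:b_C(p_0)\in I\}$ lie in $\cP(T)$ if $A$ is large enough. Let $Z_T$ be the set of $p\in\cK$ such that, for at least one triple,
\[
\bigl|D_{\cS(p_0,I)}(p,\Delta)-D_{\cS(p_0,I)}(p,\Delta_*)\bigr|>\theta T^{2\delta-1}.
\]
By Theorem \ref{scales}, $\operatorname{area}(Z_T)\ll\theta^{-6}T^{-\sigma}\log T\ll T^{-\sigma/2}$.

Put $r_T=\theta T^{-\delta-\omega}$, so that $r_T\ge T^{-3+1/2}$. Let $E_T$ be the set of $p$ for which the whole disk of radius $r_T$ about $p$ lies in $Z_T$. Then $E_T$ is covered by $O(T^{-\sigma/2}r_T^{-2})$ disks of radius $2r_T$. The series $\sum_TT^{-\sigma/2}r_T^{-\sigma/6}$ converges, so $\limsup E_T$ has Hausdorff dimension at most $2-\sigma/6$.

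From now on, fix an interior point $p$ of $\cK$ outside $\limsup E_T$. Constants may depend on $p$.

\smallskip
\emph{Step 2: windows of fixed length.} Let $c$ be the constant of Theorem \ref{count} for $\cP_p$, and put $g(x)=c\,\delta x^{\delta-1}$. For an interval $I$, let $M(I,\Delta)$ be the number of ordered pairs $C\ne C'$ with
\[
b_C(p)\in I\qquad\text{and}\qquad|b_C(p)-b_{C'}(p)|\le\Delta.
\]
We claim that, for $I\subset[T/2,4T]$ and $T^{1-\delta-\omega/2}\le\Delta\le\Delta_*/2$,
\begin{equation}\label{window}
M(I,\Delta)=2\Delta\Bigl(\int_Ig(x)^2dx+O(\theta T^{2\delta-1})\Bigr).
\end{equation}

First consider windows of length $\Delta\asymp\Delta_*$, and any $I\subset[T/4,8T]$. By Theorem \ref{count}, the number of curvatures within $\Delta$ of a point $x\in I$ is $2\Delta g(x)+O(T^{\delta-2\eta})$. Sum this over the curvatures $x\in I$, using Theorem \ref{count} again and partial summation. This gives \eqref{window} for such $\Delta$, with $T^{-\eta}\le\theta$ in place of $\theta$.

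Now take $\Delta$ in the range of the claim. Choose $p'\in\cK\setminus Z_T$ with $|p'-p|\le r_T$, and a grid point $p_0$ with $|p_0-p|\le\theta$. For circles with $b_C\asymp T$, \eqref{lip} gives
\[
b_C(p')=b_C(p)+O(\theta\Delta),\qquad b_C(p_0)=b_C(p)+O(\theta T).
\]
Note also that $\Delta_*\le\theta T$. Enlarge $I$ by $O(\theta T)$ to a grid interval $I^+$, and enlarge $\Delta$ by a factor $1+O(\theta)$ to a grid value $\Delta^+$. With suitable implied constants and $\cS^+=\cS(p_0,I^+)$, we have
\[
M(I,\Delta)\le2\Delta^+D_{\cS^+}(p',\Delta^+)\le2\Delta^+\bigl(D_{\cS^+}(p',\Delta_*)+\theta T^{2\delta-1}\bigr).
\]
In the same way,
\[
2\Delta_*D_{\cS^+}(p',\Delta_*)\le M\bigl(I^{++},(1+O(\theta))\Delta_*\bigr),
\]
where $I^{++}$ is an $O(\theta T)$-enlargement of $I$. The right side was evaluated in the previous paragraph, and we obtain the upper bound in \eqref{window}. Shrinking the intervals and windows instead of enlarging them reverses each inequality and gives the lower bound. (The lower bound is trivial if $|I|\ll\theta T$.)

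\smallskip
\emph{Step 3: unfolding.} Put $\kappa=\sigma/100$. Let $N^{-\kappa}\le s\le N^\kappa$ and $N^{1/(4\delta)}\ll T\ll N^{1/\delta}$. Since $\sigma\le\omega/100$, any $\Delta\asymp sT^{1-\delta}$ lies in the range of \eqref{window}.

Split $[T,2T)$ into intervals $I$ of length $\asymp\theta^{1/2}T$, and choose a point $X$ in each. Let $b_i\in I$. The condition $|\lambda_i-\lambda_j|\le s$ lies between two conditions of the form
\[
|b_i-b_j|\le\bigl(1+O(\theta^{1/2})\bigr)\frac s{g(X)}.
\]
By \eqref{window}, the number of pairs $i\ne j$ with $b_i\in I$ and $|\lambda_i-\lambda_j|\le s$ is therefore
\[
2s\int_Ig(x)\,dx+O(s\theta T^\delta).
\]
The same formula holds for subintervals of $I$. Sum it over $I$ and over $T$. The errors add up to $O(sN^{1-\sigma/(40\delta)})=O(sN^{1-\kappa})$. The pairs with $b_i\ll N^{1/(4\delta)}$ number $O(N^{1/2})$. Hence, for $N'=N$ and for $N'=N-s$,
\[
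\#\{(i,j):i\ne j,\ \lambda_i\le N',\ |\lambda_i-\lambda_j|\le s\}=2sN+O(sN^{1-\kappa}).
\]
The quantity $NR_N(s)$ lies between these two counts. This proves Theorem \ref{main}.\qed

\subsection{Number variance}
We prove Corollary \ref{var}. Theorem \ref{count} gives $\#\{\lambda_i\le N\}=N+O(N^{1-\kappa})$. Therefore
\[
\int_0^Nn(x,L)\,dx=LN+O(LN^{1-\kappa}).
\]
Next put
\[
W(N)=\sum_{\lambda_i,\lambda_j\le N}(L-|\lambda_i-\lambda_j|)_+=L\,\#\{\lambda_i\le N\}+N\int_0^LR_N(s)\,ds.
\]
For $s\ge N^{-\kappa}$ we use Theorem \ref{main}, and for smaller $s$ we use $R_N(s)\le R_N(N^{-\kappa})$. This gives $W(N)=N(L+L^2)+O(L^2N^{1-\kappa})$. Finally,
\[
W(N)-O(L^3)\le\int_0^Nn(x,L)^2dx\le W(N+L).
\]
Expanding the square proves the corollary.\qed

\subsection{Integer parts}
We prove Corollary \ref{int}. Put $N=c(T+1)^\delta$ and $L=N^{\kappa/2}$. The number $r(m)$ counts the $\lambda_i$ in the interval $J_m=[cm^\delta,c(m+1)^\delta)$, whose length is $|J_m|=c\delta m^{\delta-1}+O(m^{\delta-2})$. For $m\ge T^{1/2}$ we have $|J_m|\ge L$.

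Let $J_m^+$ be $J_m$ extended by $L$ to the left, and let $J_m^-$ be $J_m$ shortened by $L$ on the right. Then
\[
\frac1L\int_{J_m^-}n(x,L)\,dx\le r(m)\le\frac1L\int_{J_m^+}n(x,L)\,dx,
\]
and so
\[
\bigl|r(m)-|J_m|\bigr|\le L+\frac1L\int_{J_m^+}|n(x,L)-L|\,dx.
\]
The intervals $J_m^+$ with $m\ge T^{1/2}$ have bounded overlap. By Cauchy--Schwarz and Corollary \ref{var}, the sum of the right side over $T^{1/2}\le m\le T$ is $O(TL+NL^{-1/2})$. The terms with $m<T^{1/2}$ contribute $O(T^{\delta/2})$. Since $\delta>1$, this proves the first assertion for some $\kappa'>0$, which we may take smaller than $1$.

Each $m\in[T,2T]$ with $r(m)=0$ contributes $\gg T^{\delta-1}$ to the corresponding sum. Summing over dyadic ranges gives the second assertion. For the third, we restrict the sum to primes. By the prime number theorem, the sum of $c\delta m^{\delta-1}$ over primes $m\le T$ is asymptotic to $cT^\delta/\log T$.\qed

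\end{document}
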